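\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{\mathbb R}
\def\Sph{\mathbb S}
\def\Ric{\operatorname{Ric}}
\def\Rm{\operatorname{Rm}}
\def\vol{\operatorname{vol}}
\def\sech{\operatorname{sech}}
\def\artanh{\operatorname{artanh}}
\def\vr{\varrho}
\def\vp{\varphi}
\def\eps{\varepsilon}
\def\cL{\mathcal L}
\def\cI{\mathcal I}
\def\cN{\mathcal N}
\numberwithin{equation}{section}

\begin{document}
\title[Ancient pancakes and measures]{\bf Ancient pancake solutions of Ricci flow and measures on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, in every dimension $n\ge3$, the axially symmetric ancient solutions of Ricci flow with bounded nonnegative curvature operator which collapse along the orbits of the symmetry and in no other direction. They are parametrized by finite measures on $\Sph^{n-2}$. Those on the sphere $\Sph^n$ correspond exactly to the measures not supported in a closed hemisphere, so their moduli space is infinite dimensional already for $n=3$. The measure is recovered from an almost conserved flux. The key step in the proof of uniqueness is to slide one solution against another in time, using the harmonic map heat flow as a comparison principle. As applications we list all noncompact, simply connected, axially symmetric ancient solutions of bounded curvature in dimension three, and we obtain an infinite dimensional family of steady gradient solitons with nonnegative curvature operator in each dimension $n\ge4$.
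\end{abstract}
\maketitle

\section{Introduction}

Blowing up a singularity of Ricci flow produces an ancient solution, and it is a basic problem to describe all solutions of this kind. On closed surfaces this was done by Daskalopoulos, Hamilton and \v Se\v sum \cite{DHS}. In dimension three the noncollapsed ones were classified by Brendle \cite{Br} and by Brendle, Daskalopoulos and \v Se\v sum \cite{BDS}. Much less is known about the {\it collapsed} ones, which are not $\kappa$-noncollapsed on all scales for any $\kappa>0$. Bakas, Kong and Ni \cite{BKN} analyzed Fateev's collapsed type-II solutions on $\Sph^3$ \cite{Fa} and built type-I solutions in higher dimensions. They asked for further type-II examples and for noncompact ones. Doubting that a general classification is feasible, they proposed to attempt one for homogeneous and cohomogeneity one solutions.

Several examples have been found since. Lai constructed the flying wing steady solitons \cite{L1}, and proved that three dimensional steady gradient solitons are $\mathsf O(2)$-symmetric \cite{L2}. Chan, Lai and Lee \cite{CLL} obtained an $(n-2)$-parameter family of steady solitons with nonnegative curvature operator. Bourni, Buttsworth, Lafuente and Langford \cite{BBLL} constructed one pancake-shaped solution on each $\Sph^n$, invariant under $\mathsf O(2)\times\mathsf O(n-1)$. These constructions give finite dimensional families and do not address uniqueness. In this paper we prove a classification in which the symmetry group has cohomogeneity $n-1$, and the answer is infinite dimensional.

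We call a solution $(M^n,g(t))$ {\it axially symmetric} if
\begin{equation}\label{warp}
g(t)=h(t)+\vp(\cdot,t)^2\,d\theta^2,\qquad\theta\in\R/2\pi\mathbb Z ,
\end{equation}
where $h$ is a metric on a connected manifold $B^{n-1}$ with nonempty boundary, $\vp>0$ in the interior, and the circles close up smoothly along the {\it axis} $\partial B=\{\vp=0\}$. A {\it pancake} is a complete, collapsed, axially symmetric solution on $(-\infty,t_0]$, with bounded nonnegative curvature operator, whose orbit space does not collapse. The last condition means that for some $\kappa>0$
\begin{equation}\label{vol}
\vol_{h(t)}B_t(q,\rho)\ge\kappa\rho^{n-1}\quad\text{for all balls of $(B,h(t))$ disjoint from $\partial B$.}
\end{equation}
No asymptotic behavior is assumed. We identify solutions which agree for $t\ll0$. We shall see that $\vp$ is bounded on any pancake, and we call the pancake {\it normalized} if it is scaled so that $\sup\vp=1$, the supremum being over space and time.

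For a nonzero finite nonnegative Borel measure $\mu$ on $\Sph^{n-2}\subset\R^{n-1}$ let
$$
v_\mu(z)=\int e^{\nu\cdot z}\,d\mu(\nu),\qquad z\in\R^{n-1}.
$$
We call $\mu$ {\it admissible} if $|D\log v_\mu|$ has a positive lower bound on $\{v_\mu\ge L\}$ for some $L$. This condition expresses the boundedness of the curvature. It holds for every $\mu$ when $n=3$, and in all dimensions when $\mu$ is not supported in a closed hemisphere.

\begin{theorem}\label{main}
Let $n\ge3$. To each admissible measure $\mu$ on $\Sph^{n-2}$ there corresponds a normalized pancake $g_\mu$, of type-II, such that the following hold.

(1) Every normalized pancake is isometric to some $g_\mu$.

(2) The flows $g_\mu$ and $g_{\mu'}$ are isometric if and only if $v_\mu$ and $v_{\mu'}$ differ by a Euclidean motion of $\R^{n-1}$.

(3) If $\mu$ is not supported in a closed hemisphere, then $g_\mu$ lives on $\Sph^n$ and has positive curvature operator. Otherwise $g_\mu$ is noncompact.

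(4) The complement of the axis is $\R^{n-1}\times\mathsf S^1$, and there $g_\mu(t)\to|dz|^2+d\theta^2$ as $t\to-\infty$. For constants $K,C$ depending only on $n$, the set of points at distance at least $K$ from the axis at time $t$ lies between $\{v_\mu\le C^{-1}e^{-2t}\}$ and $\{v_\mu\le Ce^{-2t}\}$.
\end{theorem}

Thus, after distances are divided by $|t|$, the solution looks like the convex set $\{z:\nu\cdot z\le2\text{ for all }\nu\in\operatorname{supp}\mu\}$. This shape records only the support of $\mu$, while the solution remembers the whole measure. For noncompact simply connected three-manifolds, neither the sign of the curvature nor (\ref{vol}) has to be assumed.

\begin{theorem}\label{three}
Up to scaling, the complete, noncompact, simply connected, axially symmetric, three dimensional ancient solutions of bounded curvature are flat $\R^3$, the shrinking cylinder $\Sph^2\times\R$, the Bryant soliton, and the solutions $g_\mu$ with $\mu$ any nonzero finite measure on a closed half circle.
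\end{theorem}

\begin{corollary}\label{solitons}
If $\mu$ is supported in $\{\nu:\nu\cdot y=2\}$ for some $y\in\R^{n-1}$, then $g_\mu$ is a steady gradient soliton. In particular, for $n\ge4$ the steady gradient solitons with bounded nonnegative curvature operator contain an infinite dimensional family.
\end{corollary}

The proof has three parts. In Sections 2 and 3 we show that $r=\artanh\vp$ is concave, and that a pancake approaches a flat cylinder exponentially fast away from its axis. In Section 4 we show that a flux through the level sets of $r$ is almost conserved. Its limit solves $\Delta v=v$, and so defines $\mu$. In Section 5 we compare two pancakes with the same measure. After a large time shift one of them maps onto the other by a distance nonincreasing map, and we show that the shift can be reduced to zero. The estimates of Section 4 also give existence, which is proved in Section 6. One computation is left to the Appendix.

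Several ideas have antecedents. Measures on spheres were used to construct fronts by Hamel and Nadirashvili \cite{HN} for the KPP equation, and by Monneau, Roquejoffre and Roussier-Michon \cite{MRR} for forced mean curvature flow. The latter is the law which the edge of a pancake approximately obeys. Polytope-shaped ancient mean curvature flows are due to Bourni, Langford and Tinaglia \cite{BLT}. Proposition \ref{bounded} is an analogue of Wang's slab theorem \cite{Wa}, and the gradient bound in Proposition \ref{concave} is of Modica's type \cite{Mo}. The control of Lipschitz constants by the harmonic map heat flow coupled with Ricci flow comes from Lee and Tam \cite{LT} and Lee and Wan \cite{LW}. The sliding method is due to Berestycki and Nirenberg \cite{BN}.

The symmetry (\ref{warp}) is a hypothesis throughout, and we do not address whether it can be removed. Fateev's solutions, in which two circles collapse, do not satisfy (\ref{vol}) and are not treated.

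\section{Preliminaries}

\subsection{} Put $m=n-1$ and $\square=\partial_t-\Delta_g$. We write $D$ and $\Delta_0$ for the Euclidean derivative and Laplacian on $\R^m$. Functions on $B$ are identified with invariant functions on $M$.

The curvature operator of (\ref{warp}) is the direct sum of that of $h$ and of $-\vp^{-1}\nabla_h^2\vp$. So $\Rm\ge0$ means that $\Rm_h\ge0$ and $\vp$ is concave. The double of $B$ is a totally geodesic hypersurface of $M$. On it $\vp$ is a smooth odd function, with $|\nabla\vp|=1$ along $\partial B$. In particular $B$ is convex, the Bishop--Gromov inequality holds in $B$, and the {\it depth} $\vr=d_t(\cdot,\partial B)$ is concave. Concavity of $\vp$ gives
\begin{equation}\label{conc}
\vp\le\vr,\qquad|\nabla\vp|\le\vp/\vr,\qquad|\vp(q')-\vp(q)|\le\vp(q)\,d_t(q,q')/\vr(q).
\end{equation}
The Ricci flow equation reads
\begin{equation}\label{rf}
\partial_th=-2\Ric_h+2\vp^{-1}\nabla_h^2\vp,\qquad\partial_t\vp=\Delta_h\vp ,
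\end{equation}
and the second equation says that $\square\log\vp=0$ off the axis. All of $h,\vp,\vr$ are nonincreasing in $t$. Differentiating the length of a minimal geodesic $\gamma$ from $\partial B$ to $q$, we get for almost every $t$
\begin{equation}\label{recede}
-\partial_t\vr(q,t)\ge\int_\gamma\Ric(\gamma',\gamma')\ge\int_\gamma-\frac{\vp''}{\vp}.
\end{equation}

\subsection{} We use the following combination of \cite[Corollary 11.6]{P}, \cite[Theorem 3.1]{Ch} and Shi's local estimates \cite[Chapter 14]{C+}.

\begin{theorem}[Perelman, Chen, Shi]\label{PCS}
Let $g(t)$, $-T\le t\le t_1$, with $T=\infty$ allowed, be a possibly incomplete Ricci flow with $\Rm\ge0$. Suppose that $B_{t_1}(q,\rho)$ is relatively compact and has volume at least $\kappa\rho^n$. If $t_1+T<\rho^2$, suppose also that this volume bound holds at all earlier times, and that $|\nabla^k\Rm|\le C_k\rho^{-2-k}$ on $B_{-T}(q,\rho)$ for all $k$. Then $|\nabla^k\Rm|\le C_k'\rho^{-2-k}$ on $B_{t_1}(q,\rho/8)$, where $C'_k$ depends only on $n,\kappa,k$ and the $C_j$.
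\end{theorem}

When $\rho\le\vr(q)/2$, it suffices to assume the corresponding volume bound for the ball in $B$. To see this, let $\theta$ range over $\R$, and note that by (\ref{conc}) $\vp$ varies by a factor at most $3$ on the ball. We also use \cite[Lemma 8.3]{P}: if $\Ric\le C$ on the unit balls about $q$ and $q'$, then $\partial_td_t(q,q')\ge-C'$.

Every positive solution of $\Delta_0v=v$ on $\R^m$ equals $v_\mu$ for a unique $\mu$ \cite{CL}. The function $F=\log v$ is convex and satisfies $\Delta_0F+|DF|^2=1$. Its derivatives are cumulants of a probability measure on the sphere, so they are bounded by dimensional constants. The mean of $v$ over the sphere of radius $|y|$ about $z$ is $\cI(y)v(z)$, where $\cI(y)$ is the mean of $e^{\nu\cdot y}$ over $\nu$. It satisfies
\begin{equation}\label{bessel}
\cI(y)\ge c(1+|y|)^{-m}e^{|y|}.
\end{equation}

\subsection{} We now show that the orbits have bounded length.

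\begin{proposition}\label{bounded}
On a pancake $|\nabla^k\Rm|\le C_k\vr^{-2-k}$, and $\vp$ is bounded.
\end{proposition}
\begin{proof}
The first claim follows from (\ref{vol}) and Theorem \ref{PCS}.

Suppose that $\vr\le L\vp$ everywhere, and that $|\Rm|\le\rho^{-2}$ on $B(q,\rho)$. Then some $q'\in B(q,\rho/2)$ has $\vp(q')\ge c\rho$. If $\vr(q)\ge\rho/10$ we take $q'=q$. Otherwise we follow a gradient line of $\vp$ for length $\rho/10$ from the nearest point of the axis, using $|\nabla_h^2\vp|\le\rho^{-2}\vp$. Since $\vr(q')\ge\vp(q')$, (\ref{vol}) and (\ref{conc}) give $\vol_gB(q,\rho)\ge c'\rho^n$. So the solution is noncollapsed, contrary to assumption.

Hence there is $(q,t_1)$ at which the values $\vr_1,\vp_1$ have $\vr_1/\vp_1$ as large as we like. Let $\tau=t_1-t$. As long as $\vp(q,t)\le2\vp_1$, (\ref{conc}) and (\ref{recede}) give $\partial_\tau\vr\ge(1-\vp/\vr)/(2\vp)\ge1/(8\vp_1)$ at $q$. Also $\partial_\tau\log\vp\le C\vr^{-2}$, so $\log(\vp/\vp_1)\le8C\vp_1/\vr_1<\log2$. Thus for all $\tau$ we have $\vp(q,t)\le2\vp_1$, and $\vr(q,t)$ grows at least linearly. Distances grow at most linearly, at a rate independent of the points. By (\ref{conc}), $\lim_{t\to-\infty}\vp(q',t)$ is bounded independently of $q'$.
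\end{proof}

From now on pancakes are normalized. Set
$$
r=\artanh\vp,\qquad w=1-\vp^2,\qquad P=|\nabla r|^2,\qquad Q=1-P,\qquad H=\nabla_h^2r .
$$
On the cigar $dr^2+\tanh^2r\,d\theta^2$ the function $r$ is the depth. In general, with $\cL=\square+4\coth(2r)\nabla_{\nabla r}$,
\begin{equation}\label{req}
\partial_tr=\Delta_hr-2\vp P,\qquad\cL r=2\coth(2r)P,\qquad\cL Q=2|H|^2 .
\end{equation}
These identities and the next proposition are proved in the Appendix.

\begin{proposition}\label{concave}
On a normalized pancake $\vp<1$, $P\le1$ and $H\le0$. On a compact axially symmetric solution with $\Rm\ge0$ these three conditions, taken together, are preserved.
\end{proposition}

In particular $r\le\vr$, and $1-\vp'\ge\vp^2$ along the geodesic in (\ref{recede}). On the part of it where $\vp'\ge0$ we have $-\vp''/\vp=\big((1-\vp')/\vp\big)'+(1-\vp')\vp'/\vp^2$. Integrating,
\begin{equation}\label{speed}
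-\partial_t\vr\ge2\vp .
\end{equation}
By (\ref{req}) we also have
\begin{equation}\label{Rlow}
R\ge-2\Delta_h\vp/\vp\ge4wP .
\end{equation}
So $R\ge4$ on the axis, and pancakes are of type-II.

\subsection{}\label{approx} Our estimates will be proved at the same time for the compact flows used to construct $g_\mu$. Let $\mu$ have full support, let $F=\log v_\mu$, and let $T$ be large. Then $\ell=2T-F$ is concave with $|D\ell|<1$, and $\Omega=\{\ell>0\}$ is a smooth bounded convex domain. Let $\sigma$ be the distance to $\partial\Omega$, and let $\gamma_\sigma$ be the metrics on its level sets.

Fix a small $\eps_0<1/T$, and let $r$ be a regularized minimum of $\sigma$ and $\ell+\eps_0$. This function is smooth and concave, with $|Dr|\le1$. It equals $\sigma$ on $\{\sigma\le\eps_0/2\}$, and $\ell+\eps_0$ outside a thin collar. On $\{\sigma\le\eps_0/2\}$ replace the flat metric by $d\sigma^2+\gamma_{\eta(\sigma)}$, where $\eta$ is convex, constant near $0$, and equal to $\sigma$ near $\eps_0/2$. This is the metric of a convex hypersurface in $\R^{m+1}$, and $\sigma$ is still concave for it.

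We obtain a metric $h\le|dz|^2$ on $B=\overline\Omega$ with $\vr=\sigma$. With $\vp=\tanh r$, (\ref{warp}) is a smooth metric on $\Sph^n$ with $\Rm\ge0$, $P\le1$ and $H\le0$. The Ricci flow starting from it at time $-T$ will be called an {\it approximating solution}. The mean value property and (\ref{bessel}) give
\begin{equation}\label{init}
r\ge\vr-C\log(2+\vr)\quad\text{at }t=-T .
\end{equation}
Hence initially $w+|\nabla^k\Rm|\le C_ke^{-\vr}$ where $\vr$ is large, with dimensional constants. For a pancake we put $T=\infty$.

\section{The flat cylinder at $t=-\infty$}

In this section and the next, $g(t)$ is a normalized pancake or an approximating solution. Constants depend only on $n$ and on the number of derivatives, unless stated otherwise.

\begin{proposition}\label{flat}
There is a time independent chart $z$ mapping the interior of $B$ onto $\R^m$, respectively $\Omega$, with $h(t)\le|dz|^2$. There are constants $a,K>0$ such that on $\{\vr\ge K\}$
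\begin{gather}
|D^k(h-|dz|^2)|+|\nabla^k\Rm|+w\le C_ke^{-a\vr},\qquad|D^{k+1}r|\le C_k,\label{exp}\\
r\ge\vr-C\log\vr\ge\vr/2,\label{rlow}\\
\vr(\cdot,t-\tau)\ge\vr(\cdot,t)+2\tau-C\qquad(\tau\ge0).\label{two}
\end{gather}
\end{proposition}

Points with $\vr\ge K$ will be called {\it deep}. We enlarge $K$ finitely many times without comment. For a pancake, $z$ is unique up to Euclidean motions.

\begin{proof}
{\it Step 1: the chart.} For an approximating solution $z$ is the given coordinate. For a pancake, (\ref{speed}) shows that the depth of each interior point grows at least linearly as $t\to-\infty$. By Proposition \ref{bounded}, $h(t)$ increases smoothly to a flat metric $h_\infty$. This metric is complete because $\vr\to\infty$. It has Euclidean volume growth by (\ref{vol}), because $h_\infty\le2h(t)$ where $\vr$ is large. So it is isometric to $\R^m$, and this defines $z$. By (\ref{conc}), $\vp$ increases to a constant, which must be $1$.

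{\it Step 2: removing the dependence on $\kappa$.} By (\ref{recede}), $-\partial_t\vr\ge1-1/\vr\ge1/2$ at deep points. Fix $q$, and let $\mathsf v(t)$ be the volume of $B_t(q,\vr(q,t)/16)\subset B$ divided by that of a Euclidean ball of the same radius. Then $\mathsf v\to1$ as $t\to-T$.

Suppose that $\mathsf v\ge1/2$ up to a time $t_1$ at which $q$ is deep. Theorem \ref{PCS} gives $|\nabla^k\Rm|\le C_k\vr(q,t)^{-2-k}$ on these balls for $t\le t_1$. All of them contain the Euclidean ball of radius $\vr(q,t_1)/16$ about $q$. On that ball, integration in time gives $h(t_1)\ge e^{-C/K}|dz|^2$. Hence $\mathsf v(t_1)\ge3/4$ if $K$ is large. By continuity $\mathsf v\ge1/2$ as long as $q$ is deep. Therefore at all deep points
$$
|\nabla^k\Rm|\le C_k\vr^{-2-k},\qquad|D^k(h-|dz|^2)|\le C_k\vr^{-1-k}.
$$

{\it Step 3: exponential decay.} Let $z=0$ have depth $\vr_1\ge2K$ at time $t_1$, and put $\tau=t_1-t$. On the cone $|z|\le\vr_1/2+\tau/4$ the depth is at least $\vr_1/2+\tau/4$. There $\square R\le2R^2\le C(\vr_1+\tau)^{-2}R$. So $R$ is a subsolution up to a function of time bounded above and below. For small $a$ and large $K$, the function
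$$
e^{-a(2\vr_1+\tau)}\sum_i\cosh(4a\sqrt m\,z_i)
$$
is a supersolution in the cone, and is at least $1/2$ on the lateral boundary. If $T=\infty$, then $R\to0$ uniformly on the slices as $\tau\to\infty$. If $T<\infty$, then $R\le Ce^{-\vr}$ on the initial slice. The maximum principle gives $R(0,t_1)\le Ce^{-2a\vr_1}$.

Interpolation bounds $\nabla^k\Rm$, and integration in time bounds $h-|dz|^2$ and $\log\vp$. The derivatives of $r$ are bounded by parabolic regularity for (\ref{req}), since $P\le1$. This proves (\ref{exp}), and (\ref{two}) follows from (\ref{speed}).

{\it Step 4: proof of (\ref{rlow}).} With the same notation put $\eta=1/\vr_1$ and $\sigma=\vr_1/2+\tau$. By (\ref{two}), $\vr\ge2\sigma-|z|-C$. Consider the cone $2\sigma-|z|\ge C_1\log\vr_1$. If $C_1$ is large, the coefficients of $\square$ differ there from those of $\partial_t-\Delta_0$ by $O(\eta^2)$. Hence
$$
u=\cI((2-\eta)z)\,e^{-(2-\eta)(2-\eta/2)\sigma}
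$$
is a supersolution. By (\ref{bessel}), $u\ge\vr_1^{-C}e^{\eta\sigma/4}e^{-2(2\sigma-|z|)}$. So the caloric function $-\log\vp$ is at most $\vr_1^{C'}u$ on the lateral boundary. The same holds on the initial slice by (\ref{init}). If $T=\infty$, it holds on the slices up to an error tending to $0$ as $\tau\to\infty$, by (\ref{exp}). Therefore $-\log\vp(0,t_1)\le\vr_1^{C''}e^{-2\vr_1}$, which is (\ref{rlow}).
\end{proof}

\begin{lemma}\label{edge}
If $t\ge-T+1$, $p$ is deep and $d_t(p,q)\le L\vr(p,t)$, then $|\nabla^k\Rm|+|\nabla_h^{k+1}r|\le C(k,L)$ at $(q,t)$.
\end{lemma}
\begin{proof}
We may assume that $q$ is not deep. By Bishop--Gromov, balls of $B$ near $q$ of radius at most $1$ have volume ratio at least $c(L)$. By concavity of $r$ on the segment from $q$ to $p$, some point within distance $1/2$ of $q$ has $r\ge c(L)$. So the unit ball of $M$ about $q$ has volume at least $c(L)$, and Theorem \ref{PCS} applies. The derivatives of $\vp$ are controlled by those of $\Rm$, and $w\ge c$ at $q$.
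\end{proof}

\section{The measure of a pancake}

\subsection{} Fix a point $p$ which is deep at time $t_1$. Normalize $z(p)=0$, and put $\tau=t_1-t$ and $T_1=t_1+T$. We consider $\tau\ge\tau_0$, where $\tau_0$ is a large constant. Let $d=d_t(p,\cdot)$ and $\Lambda=\tau^{1/10}$. By (\ref{rlow}) and (\ref{two}), $r(p,t)\ge2\tau-C_0\log\tau$. So the {\it excess}
$$
A=r+d-2\tau+(C_0+1)\log\tau
$$
is at least $\log\tau$. At a point with $d\ge\tau$, let $\gamma'$ be the unit direction of a minimal geodesic to $p$. Concavity of $r$ gives $\langle\nabla r,\gamma'\rangle\ge(r(p,t)-r)/d\ge1-A/\tau$. Hence
\begin{equation}\label{first}
Q\le2A/\tau,\qquad|\nabla A|^2=|\nabla r-\gamma'|^2\le2A/\tau .
\end{equation}
The set $\{r\ge\Lambda/2\}$ is convex, and on it $h$ is Euclidean up to $O(\tau^{-\infty})$. So at its points with $d\le3\tau$ we have $d=|z|$ and $\gamma'=-z/|z|$, up to $O(\tau^{-\infty})$.

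The bound (\ref{first}) for $Q$ just fails to be integrable in $\tau$. The next lemma gains a power.

\begin{lemma}\label{gain}
Suppose that $\tau\le T_1-\sqrt{T_1}$ if $T<\infty$. If $\Lambda\le r\le2\Lambda$ and $A\le\tau^{3/5}$ at $(q,t)$, then $Q\le CA\tau^{-21/20}$ there.
\end{lemma}
\begin{proof}
Keep $\tau$ and $\Lambda$ fixed, and put $\eps=A(q,t)/\tau\in[\tau^{-1},\tau^{-2/5}]$. We write $X\lesssim Y$ if $X\le C_\beta\tau^\beta Y$ for every $\beta>0$. By Lemma \ref{edge}, all derivatives of $r$ are bounded in the regions considered below. We may therefore interpolate on unit balls, working in the double of $B$ near the axis.

First follow the fixed point $q$ backward in time. As long as $A\le2\eps\tau$ at $q$, (\ref{first}) gives $|Dr+z/|z||\le C\sqrt\eps$ near $q$. Hence $|H|\lesssim\sqrt\eps$, and $|\partial_tA|\lesssim\sqrt\eps$ by (\ref{req}). Since $\eps\tau\ge\sqrt{\eps\tau}$, the bound $A\le2\eps\tau$ persists for a time $\tau^{1/3}$. By (\ref{first}), $\sqrt A$ is $\tau^{-1/2}$-Lipschitz in space. So on the region of points $(q',t')$ with $d_{t'}(q,q')\le\tau^{1/2}$ and $t-\tau^{1/3}\le t'\le t$,
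$$
A\le C\eps\tau,\qquad Q\le C\eps,\qquad|\nabla Q|+|\nabla^2Q|\lesssim\eps .
$$

Next we claim that
\begin{equation}\label{hess}
|H|\lesssim\sqrt\eps/\Lambda\quad\text{on }\ \mathcal U=\{d_{t'}(q,\cdot)\le\Lambda^2,\ t-\Lambda^2\le t'\le t\}.
\end{equation}
Consider first a point with $r\ge2\Lambda$ within distance $3\Lambda$ of $\mathcal U$. On the backward parabolic cylinder of radius $\Lambda$ about it, (\ref{req}) gives $(\partial_t-\Delta_0)Dr=2DQ+O(\tau^{-\infty})$. By (\ref{first}), the oscillation of $Dr$ on this cylinder is at most $C\sqrt\eps$. The interior gradient estimate for the heat equation gives $|H|\lesssim\sqrt\eps/\Lambda+\Lambda\eps$, and $\Lambda\eps\le\sqrt\eps/\Lambda$. From a point of $\mathcal U$ with $r<2\Lambda$, follow the gradient line of $r$ until $r=2\Lambda$. Its length is at most $3\Lambda$, and Bochner's formula gives
$$
\nabla_{\nabla r}(-\Delta_hr)=|H|^2+\Ric_h(\nabla r,\nabla r)+\tfrac12\Delta_hQ\ge\tfrac12\Delta_hQ .
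$$
So $-\Delta_hr\lesssim\sqrt\eps/\Lambda+\Lambda\eps$ at the starting point. As $H\le0$, this proves (\ref{hess}).

Finally let $\zeta=\Lambda^{-4}d_{t'}(q,\cdot)^2+\Lambda^{-2}(t-t')$. Laplacian comparison and the distance estimate of Section 2.2 give $\cL\zeta\ge-C\Lambda^{-2}\coth2r$ on $\mathcal U$, in the barrier sense. By (\ref{req}) and (\ref{hess}), $\cL r\ge\coth2r$ and $\cL Q\lesssim\eps\Lambda^{-2}$. Moreover $Q=0$ on the axis, and $Q\le C\eps\zeta$ on the rest of the parabolic boundary. The maximum principle gives $Q\le C\eps\zeta+C_\beta\tau^\beta\eps\Lambda^{-2}r$ on $\mathcal U$. At $(q,t)$ this is $Q\lesssim\eps/\Lambda$.
\end{proof}

\subsection{} Let $G$ be the decaying fundamental solution of $1-\Delta_0$. For $|z|\ge1$ we have $c|z|^{-m}e^{-|z|}\le G\le Ce^{-|z|}$ and $DG=-G\,(1+O(|z|^{-1}))\,z/|z|$. For $\Lambda\le s\le2\Lambda$ define
$$
W(s,\tau)=e^{2\tau-s}\int_{\R^m\setminus\{r>s\}}G\,dz,\qquad
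Z(s,\tau)=e^{2\tau-s}\int_{\{r=s\}}G\,\frac{1-|Dr|^2}{|Dr|}.
$$
These level sets are regular, since $r$ is concave and $r(p,t)>s$. Fix $\chi\in C_c^\infty(1,2)$ with $\chi\ge0$ and $\int\chi=1$, and let $\Theta(\tau)=\int W(\Lambda\sigma,\tau)\chi(\sigma)\,d\sigma$.

\begin{proposition}\label{flux}
For $\tau_0\le\tau\le\tau'\le T_1$ we have $\Theta(\tau)\le C$ and
$$
|\Theta(\tau)-\Theta(\tau')|+|W(s,\tau)-\Theta(\tau)|+|W_s(s,\tau)|+|Z(s,\tau)|\le C\tau^{-1/30}.
$$
If $\vr(p,t_1)=K$, then also $\Theta\ge1/C$.
\end{proposition}
\begin{proof}
Let $U=e^{s-2\tau}W$, $\mathbf n=Dr/|Dr|$ and $Y=\int_{\{r=s\}}G|Dr|$. The divergence theorem and the coarea formula give, with all integrals over $\{r=s\}$,
\begin{equation}\label{ids}
U=\int DG\cdot\mathbf n,\quad U_s=\int\frac G{|Dr|},\quad Y=U_s-e^{s-2\tau}Z,\quad Y_s=U+\int\frac{G\Delta_0r}{|Dr|}.
\end{equation}
On the level set $\partial_tr=\Delta_0r-2|Dr|^2+O(\tau^{-\infty})$. Therefore $-U_\tau=2Y-Y_s+U+O(\tau^{-\infty})U_s$, which is
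\begin{equation}\label{Weq}
W_\tau=W_{ss}+Z-Z_s+O(\tau^{-\infty})(W+W_s).
\end{equation}

Let $\log\tau\le\lambda\le\tau^{3/5}$, and split the level set according to whether $A\le\lambda$. On the whole level set $\langle\nabla r,\gamma'\rangle\ge\tau/d$. So it is a radial graph with respect to $p$, and its area in $\{d\le\rho\}$ is at most $C\rho^m$. Also $e^{2\tau-s}G\le\tau^Ce^{-A}$. Thus the part $A>\lambda$ contributes at most $\tau^Ce^{-\lambda}$ to $W$, $W_s$ and $Z$, when these are expressed through (\ref{ids}). On the other part, (\ref{first}) shows that $|Dr|$ and $DG\cdot\mathbf n/G$ are $1+O(\lambda/\tau)$. With Lemma \ref{gain} we obtain
\begin{equation}\label{Wb}
|W_s|\le C\lambda\tau^{-1}W+\tau^Ce^{-\lambda},\qquad|Z|\le C\lambda E(\tau)W+\tau^Ce^{-\lambda}.
\end{equation}
Here $E(\tau)=\tau^{-21/20}$, except that $E(\tau)=\tau^{-1}$ on $[T_1-\sqrt{T_1},T_1]$. In particular $W\le C\Theta+\tau^Ce^{-\lambda}$. Now integrate (\ref{Weq}) against $\chi$. In the terms $W_{ss}$ and $Z_s$, move one derivative onto $\chi$, which gains a factor $\Lambda^{-1}$. The result is
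\begin{equation}\label{Th}
|\Theta'|\le C\lambda E(\tau)\Theta+\tau^{C_2}e^{-\lambda},\qquad\text{where }\int_\tau^{T_1}E(\sigma)\log\sigma\,d\sigma\le C\tau^{-1/30}.
\end{equation}
Take $\lambda=C_3\log\tau$ with $C_3$ large. Since $\Theta(\tau_0)\le C$, Gronwall's lemma and (\ref{Wb}) give the first assertion.

Now let $\vr(p,t_1)=K$. Let $\bar r(\tau)$ be the average of $r(\sqrt\tau z,t)$ against a fixed bump function in $z$. Then $|\bar r-r(p,t)|\le C\sqrt\tau$. Using (\ref{req}) and integrating $\Delta_0r$ by parts gives $\bar r'\le2+C\tau^{-1/2}$. Since $|\partial_tr|\le C$ at deep points, $\bar r(\tau_0)\le C$. By (\ref{rlow}) we conclude that $\vr(p,t)\le2\tau+C\sqrt\tau$.

So $\{r\le s\}$ contains a unit ball centered within $|z|\le2\tau+C\sqrt\tau$. Hence $\beta=\log_+(1/\Theta)$ is at most $C\sqrt\tau$, and we may take $\lambda=\beta+C_3\log\tau$ in (\ref{Th}). This gives $|\beta'|\le C(\beta+\log\tau)E+\tau^{-2}$, so $\beta$ is bounded.
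\end{proof}

\begin{corollary}\label{inv}
Let $g$ be a normalized pancake with a chart $z$, and let $s=\frac32|t|^{1/10}+O(1)$. The limit
\begin{equation}\label{vdef}
v(z)=\lim_{t\to-\infty}2e^{-2t-s}\int_{\{r(\cdot,t)\le s\}}G(z'-z)\,dz'
\end{equation}
exists, does not depend on the choice of $s$, and equals $v_\mu$ for a unique $\mu\ne0$. The function $V(z,t)=e^{2t}v(z)$ satisfies
\begin{equation}\label{Vb}
C^{-1}e^{-2\vr}\le V\le Ce^{-\vr/2}\ \text{ at deep points},\qquad V\ge C^{-1}\ \text{ elsewhere}.
\end{equation}
If normalized pancakes converge smoothly to a normalized pancake, together with their charts, then their functions $v$ converge.
\end{corollary}
\begin{proof}
Any $z$ is deep at some time $t_1$, and then $V(z,t_1)=2\lim\Theta$. The convergence is at a universal rate. Each $\Theta(\tau)$ depends continuously on the flow, so the last claim follows.

The integral in (\ref{vdef}) is a positive solution of $\Delta_0v=v$ on $\{r>s\}$, and these sets exhaust $\R^m$. So the limit is a solution too, by Harnack's inequality. By Proposition \ref{flux}, $V\le C$ at deep points and $V\ge1/C$ where $\vr=K$. The mean value property and (\ref{bessel}) now give the upper bound in (\ref{Vb}), and $|D\log v|\le1$ gives the lower one. A point which is not deep had depth $K$ at an earlier time, when $V$ was smaller.
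\end{proof}

We call $v$ the {\it invariant} of the pancake. The invariant of $g(t+\sigma)$ is $e^{2\sigma}v$. From here to the end of Section 5, constants may depend on the pancakes.

\begin{lemma}\label{cone}
On a normalized pancake, for $L\ge1$ and $t\le t_0-CL$, every point is within distance $CL$ of a point of depth at least $L$, and $P\ge c$ on $\{r\le L\}$. The measure $\mu$ is admissible.
\end{lemma}
\begin{proof}
As the curvature is bounded, any point $q$ is at any time within bounded distance of a point $q'$ with $\vp\ge c$. Indeed, if $q$ is not deep, we follow a gradient line of $\vp$ from the axis. Choose $q'$ in this way at time $t+L/c$. At time $t$ it has depth at least $L$ by (\ref{speed}), and $d_t(q,q')\le CL$. Applying this with $4L+K$ in place of $L$, we get the bound on $P$ from the concavity of $r$.

Let $F(z)=\log v(z)$ be large. By (\ref{Vb}), $z$ has depth $K$ at some very negative time. By the first claim and (\ref{Vb}), there is $z'$ with $|z-z'|\le C$ and $F(z')\le F(z)-1$. Convexity gives $|DF(z)|\ge1/C$.
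\end{proof}

\section{Uniqueness via the harmonic map heat flow}

\begin{theorem}\label{unique}
Let $(M_i,g_i)$, $i=1,2$, be normalized pancakes with charts $z_i$ and the same invariant $v$. Then $(z_2^{-1}\circ z_1)\times\mathrm{id}_{\mathsf S^1}$ extends to an isometry of the flows.
\end{theorem}

We work on $t\le t_*$, with $t_*$ sufficiently negative. By Lemma \ref{cone} both flows have bounded geometry there. A sequence of pointed time translates of $g_i$ subconverges to a normalized pancake if $r$ is bounded at the base points. It subconverges to the flat cylinder $\R^m\times\mathsf S^1$ if $r\to\infty$ there.

\subsection{} We first construct a barrier and a smooth substitute for $z$. Fix a small $\alpha>0$, depending only on the two flows.

\begin{lemma}\label{bx}
On each $M_i$ there are smooth invariant functions $b>0$ and $x:M_i\times(-\infty,t_*]\to\R^m$, and there is $c_0>0$, such that
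$$
\square b\ge2c_0b,\quad|\partial_tb|\le Cb,\quad\square x=0,\quad|\nabla x|\le C,\quad|\nabla^2x|\le Cb .
$$
Moreover $|x-z|\le Cb$ on $\{r\ge K+1\}$, and $b$ is bounded and comparable to $V(x,t)^\alpha$.
\end{lemma}
\begin{proof}
We have $\partial_tV^\alpha=2\alpha V^\alpha$, and $D^2V^\alpha$ is nonnegative with trace at most $\alpha V^\alpha$. So $\square V^\alpha\ge\frac\alpha2V^\alpha$ on $\{r\ge K\}$, by (\ref{exp}). The function $\sech r=\sqrt w$ is smooth on $M_i$. By (\ref{req}), $\square\sech r=(2-\vp^2)P\sech r$, which is nonnegative everywhere and at least $c$ on $\{r\le K+1\}$. Let $\chi_1$ be a cutoff which vanishes for $r\le K$ and equals $1$ for $r\ge K+1$. Put $b=\chi_1(r)V^\alpha+C\sech r$ with $C$ large. For small $\alpha$, (\ref{Vb}) gives $\sech r+e^{-a\vr/2}\le CV^\alpha$ at deep points. Hence $\square b\ge2c_0b$.

Next take a partition of unity on space-time, at a small fixed scale. On patches meeting $\{r\ge K+1\}$ use the function $z$. On each other patch use the value of $z$ at some deep point at bounded distance. This gives an invariant map $\tilde x$ with bounded derivatives, equal to $z$ on $\{r\ge K+1\}$. By (\ref{exp}), $\square\tilde x$ and its derivatives are $O(b)$. Solve $\square x=0$ with $x=\tilde x$ at a time $-T$, and let $T\to\infty$. The barrier gives $|x-\tilde x|\le Cb$. The remaining claims follow from interior estimates and (\ref{Vb}).
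\end{proof}

\subsection{} Let $f$ be an $\mathsf O(2)$-equivariant solution of the harmonic map heat flow from one Ricci flow $g_1(t)$ to another $g_2(t)$. In bounded geometry this flow can be started from any Lipschitz map. It is then smooth, and it exists as long as $|df|$ stays bounded (see \cite{CZ} and \cite[Section 3]{LT}). Choose orthonormal frames with $df(e_j)=\lambda_jE_j$ and $\lambda_1\ge\dots\ge\lambda_n\ge0$. Put $S=g_1-f^*g_2$ and $N=(\lambda_1^2-1)_+$. With Uhlenbeck's time derivative $D_t$, Bochner's formula reads
\begin{equation}\label{boch}
(D_t-\Delta)S(X,X)=2|\nabla df(X,\cdot)|^2+2\sum_j(1-\lambda_j^2)\Rm_2(df X,E_j,df X,E_j).
\end{equation}
Here the Ricci curvature of the domain has cancelled against $\partial_tg_1$, and the terms without $\lambda_j^2$ come from $\partial_tg_2$. Since $\Rm_2\ge0$, we get in the viscosity sense
\begin{equation}\label{Neq}
\square N\le2(1+N)\Ric_2(E_1,E_1)\,N .
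\end{equation}
We call $f$ a {\it contraction} if $N\equiv0$.

\begin{lemma}\label{strong}
Let $f$ be an ancient equivariant contraction into a normalized pancake. Suppose that the domain is the flat cylinder, or a normalized pancake for which $r_2\circ f=r_1$ does not hold identically for $t\ll0$. Then $\Ric_2(E_1,E_1)=0$ wherever $\lambda_1=1$.
\end{lemma}
\begin{proof}
We first show that any null vector $X$ of $S$ extends to a parallel, time independent vector field on the universal cover of the domain. This is clear for the cylinder, so let the domain be a pancake.

We have $S\ge0$ and $(D_t-\Delta)S\ge0$. By Hamilton's strong maximum principle \cite[Lemma 8.2]{H1} the rank of $S$ is nondecreasing in time. So for $t\ll0$ the kernel $\cN$ is a fixed parallel distribution. It is invariant under reflections, so $\partial_\theta$ is either tangent or orthogonal to it. The first alternative means that $\vp_2\circ f=\vp_1$, which is excluded.

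Hence the universal cover splits as $M'\times M''$, with $TM'=\cN$ and with $\vp_1$ constant along $M'$. Evaluating (\ref{exp}) where $r_1$ is large gives $\sup R_{M'}(t)\le Ce^{at}$. As $\square R\le2R^2$, the factor $M'$ is flat. The splitting persists for all later times \cite{CZ}. By the maximum principle, $S$ stays above $g_{M''}$ times a positive solution of the scalar heat equation. So every null vector is tangent to $M'$, as claimed.

Now $S(X,X)$ is a nonnegative supersolution with a zero. It therefore vanishes up to the time of that zero, and so do both terms on the right of (\ref{boch}). Take $X=e_1$. The second term gives $\Rm_2(E_1,E_j,E_1,E_j)=0$ when $\lambda_j<1$. The first says that $df X$ is parallel along $f$, which gives the same conclusion when $\lambda_j=1$.
\end{proof}

\subsection{} For $s>0$ let $M^s$ be the flow $(M_1,g_1(t-s))$. Its invariant is $e^{-2s}v$. Denote its functions by $r^s,b^s,x^s$. Put $u=e^{2\alpha s}b^s$, which is comparable to $V(x^s,t)^\alpha$. For $f:M^s\to M_2$ let $\xi=x_2\circ f-x^s$. Along the harmonic map heat flow
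\begin{equation}\label{xieq}
\square\xi=\sum_j(1-\lambda_j^2)\,\nabla^2x_2(E_j,E_j).
\end{equation}
Constants below do not depend on $s$ unless this is indicated.

\begin{lemma}\label{drift}
Let $\omega=A_1\log(1+A_2u)$, where $A_1$ is large and $A_2\ge2^{\alpha A_1}$. Suppose that $N\le1/10$ on $[-T,t']$, and that $|\xi|\le\omega$ at time $-T$. Then on $[-T,t']$
$$
|\xi|\le\tfrac12(1+e^{-c_s(t+T)})\,\omega\qquad\text{for some }c_s>0.
$$
If in addition $r_2\circ f\le C$ on $\{u\ge1\}$ at time $-T$, then $r_2\circ f\le C'$ on $\{u\ge1\}$ up to time $t'$.
\end{lemma}
\begin{proof}
Since $|D\log v|\le1$, (\ref{xieq}) gives $\square|\xi|\le C\,b_2\circ f\le C\min(1,ue^{\alpha|\xi|})$. When $|\xi|\le\omega$ the right side is at most $C\min(1,A_2u)$. On the other hand $\square\omega\ge c_0A_1\min(1,A_2u)$, which is at least four times as large if $A_1$ is large. Also $\square\omega\ge2c_s\omega$, because $u$ is bounded for fixed $s$. So the stated bound is a supersolution of the inequality for $|\xi|$, and the first claim follows.

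The function $\Psi=-\log V(x_2\circ f,t)$ is large exactly where $r_2\circ f$ is. There $\square\Psi\le-2+\lambda_1^2+o(1)<0$, because $D^2\log v$ is nonnegative with trace at most $1$. On $\{u=1\}$ the first claim gives $\Psi\le C$. The maximum principle on $\{u\ge1\}$ finishes the proof.
\end{proof}

Let $\Sigma$ be the set of $s>0$ for which there is an ancient equivariant contraction $f:M^s\to M_2$, defined for $t\le t_*$, with $|\xi|\le\omega/2$. The following proposition is the key step.

\begin{proposition}\label{key}
Let $s_k\to s_\infty\in(0,\infty]$ and $\eps_k\to0$. Suppose that for each $k$ there are, at arbitrarily negative times $-T$, equivariant Lipschitz maps $M^{s_k}\to M_2$ with $N\le\eps_kb^{s_k}$ and $|\xi|\le\omega$. If $s_\infty=\infty$, suppose also that they satisfy $r_2\circ f\le C$ on $\{u\ge1\}$. Then $s_k\in\Sigma$ for large $k$.
\end{proposition}
\begin{proof}
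Evolve these maps by the harmonic map heat flow. We claim that there is an integer $j\ge10$ with the following property. If $k\ge j$, $t\ge-T+j$ and $N\le1/j$ on $[-T,t]$, then at time $t$
\begin{equation}\label{small}
2(1+N)\Ric_2(E_1,E_1)\le c_0\quad\text{wherever }N>0 .
\end{equation}
If not, take a limit of counterexamples as $j\to\infty$, based at the offending points and their images. We get an ancient equivariant contraction $f$, with $\lambda_1=1$ and $\Ric_2(E_1,E_1)>0$ at the base point. Its target is not flat, so it is a pancake. By Lemma \ref{strong}, the domain is a pancake and $r_2\circ f=r_1$ for $t\ll0$.

Suppose that $s_\infty=\infty$. Then $u\to\infty$ on bounded sets about the base points. By Lemma \ref{drift}, $r_2\circ f$ is bounded in the limit. This is impossible, since $r_1$ is unbounded as $t\to-\infty$.

Suppose that $s_\infty<\infty$. Translate both charts by the value of $x^{s_k}$ at the base point. As $\xi$ is bounded, both subconverge. By Corollary \ref{inv}, the invariants of the limits satisfy $v_1=e^{-2s_\infty}v_2$. On the other hand $|\xi|\le\omega$ gives $z_2\circ f-z_1=O(e^{-\alpha r_1/2})$ where $r_1$ is large. Together with $r_2\circ f=r_1$, this shows that in the charts the large level sets of $r_2$ lie between level sets of $r_1$ whose levels differ by $o(1)$. Then (\ref{vdef}) gives $v_1=v_2$, a contradiction. This proves the claim.

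By (\ref{Neq}), $N\le\eps_ke^{Cj}b^{s_k}$ on $[-T,-T+j]$. After that, (\ref{small}) and $\square b\ge2c_0b$ give
$$
N\le\eps_ke^{C'j}e^{-c_0(t+T)}b^{s_k}
$$
as long as $N\le1/j$. For large $k$ the right side is less than $1/j$. So the flow exists up to $t_*$ and obeys this bound. Now let $T\to\infty$. By Lemma \ref{drift} the maps subconverge, and the limit has $N=0$ and $|\xi|\le\omega/2$.
\end{proof}

\begin{lemma}\label{start}
If $A_1$ and $A_2$ are fixed large enough, then $\Sigma$ contains all large $s$.
\end{lemma}
\begin{proof}
We construct the maps required in Proposition \ref{key}, at a time $-T$ with $T\gg s$. By (\ref{Vb}), a point $y\in\R^m$ with $\log V(y,-T)=L\ge C$ had depth $K$ in $M_2$ at a time $-T-L/2+O(1)$. Afterwards $\partial_tr_2\le-2\vp_2P\le-cr_2$ and $|\partial_tx_2|\le C$. Hence at time $-T$
\begin{equation}\label{out}
r_2(y)\le Ce^{-cL},\qquad|x_2(y)-y|\le C(1+L).
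\end{equation}

Let $\pi$ be the retraction of $B_1$ onto $\{r^s\ge s/8\}$ along the gradient lines of $r^s$. It is distance nonincreasing, because $r^s$ is concave. By Lemma \ref{cone} it moves points by at most $Cs$. On $\{r^s=s/8\}$ the depth is at most $s/4$, so $s\le\log V\le2s$ there by (\ref{Vb}). By (\ref{out}), $z_2^{-1}z_1\pi$ maps $\{r^s\le s/8\}$ into $\{r_2\le\delta\}$, where $\delta=Ce^{-cs}$. The exponent $c$ does not depend on $\alpha$, and we may assume that $2\alpha<c$.

Let $\Pi:B_2\to B_2$ be the identity on $\{r_2\ge1\}$. Elsewhere let it move each point along its gradient line from level $r_2$ to level $(r_2-\delta)_+/(1-\delta)$. It is $(1+C\delta)$-Lipschitz. Define
$$
f=(\Pi\circ z_2^{-1}\circ z_1\circ\pi)\times\mathrm{id}_{\mathsf S^1}.
$$
This map sends $\{r^s\le s/8\}$ into the axis, so it is well defined and Lipschitz on $M_1$.

The maps $\pi$ and $z_2^{-1}$ do not increase lengths. By (\ref{exp}), the map $z_1$ and the ratio $\vp_2/\vp_1$ contribute at most $Ce^{-as/16}b^s$ to $N$. The map $\Pi$ contributes $C\delta$, and only where $u\ge c$, that is, where $b^s\ge ce^{-2\alpha s}$. Hence $N\le o(1)b^s$ as $s\to\infty$.

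Where $r_2\circ f\ge K+1$ we have $\xi=(x_2-z_2)\circ f-(x^s-z_1)=O(u)$. Elsewhere $u\ge c$, and (\ref{out}) gives $|\xi|\le C\log(2+u)$. Here we use that $u\ge ce^{\alpha s}$ at the points moved by $\pi$. So $|\xi|\le\omega$ for large $A_1,A_2$. Finally, on $\{u\ge1\}$ we have $V(z_1\circ\pi,-T)\ge c$, and so $r_2\circ f\le C$. Proposition \ref{key} now applies to any sequence $s_k\to\infty$.
\end{proof}

\subsection{}\noindent{\sl Proof} (of Theorem \ref{unique}). Suppose that $s_*=\inf\Sigma>0$. Take $s_k'\in\Sigma$ tending to $s_*$, and put $s_k=s_*-1/k$. The time derivatives of $g_1$, $x_1$ and $b_1$ are $O(b_1)$. So the contraction for $s_k'$, viewed as a map from $M^{s_k}$, has $N\le C(s_k'-s_k)b^{s_k}$, and has $|\xi|\le\omega$ for large $k$. Proposition \ref{key} gives $s_k\in\Sigma$, a contradiction.

Thus $\inf\Sigma=0$. In the limit we obtain an ancient contraction $f:M_1\to M_2$ with $|\xi|\le Cb_1$. Exchanging the flows, we obtain another one, $f':M_2\to M_1$, with $|\xi'|\le Cb_2$. Both are proper. Where $r$ is large they are $C^1$-close to the identity in $z$, and they commute with rotations. So both have degree one.

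Let $J,J'\in[-1,1]$ be their Jacobians. For small $\eta>0$ let $\varpi(x)=\exp(-\eta\sqrt{1+|x|^2})$, and put
$$
I(t)=\int_{M_1}(1-J)\,\varpi(x_1)+\int_{M_2}(1-J')\,\varpi(x_2).
$$
This is bounded in $t$, since preimages of unit balls under $x_i$ have bounded diameter. The degree formula gives $\int_{M_2}\varpi(x_2)=\int_{M_1}J\varpi(x_2\circ f)$, and likewise for $f'$. Therefore
\begin{equation}\label{I}
I(t)\le C\eta\Big(\int_{M_1}|\xi|\,\varpi(x_1)+\int_{M_2}|\xi'|\,\varpi(x_2)\Big).
\end{equation}

To estimate the right side, let $\zeta=V(x_1,t)^{-\beta}\varpi(x_1)$ with $0<\beta\le\alpha$. Since $\log v$ is convex,
$$
(\partial_t+\Delta-R)\zeta\le(-2\beta+C\beta^2+C\eta+C\beta b_1-R)\,\zeta .
$$
Now $b_1$ is small where $r_1$ is large, and $R\ge c$ elsewhere by (\ref{Rlow}) and Lemma \ref{cone}. So for a fixed small $\beta$ and all $\eta\ll\beta$, the right side is at most $-\beta\zeta$. By (\ref{xieq}), $\square|\xi|\le Cb_1(1-J)$. Also $b_1\zeta\le C\varpi(x_1)\le C'\zeta$. Hence
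$$
\frac d{dt}\int_{M_1}|\xi|\zeta\le-\beta\int_{M_1}|\xi|\zeta+CI(t).
$$
The integral is bounded in $t$, so it is at most $C\sup I$. The same holds for $\xi'$. Then (\ref{I}) gives $\sup I\le C\eta\sup I$, with $C$ independent of $\eta$. So $I=0$ for small $\eta$.

Thus $J=1$, and $f$ is a local isometry of degree one, hence an isometry. It is then harmonic, and so independent of $t$. Letting $t\to-\infty$ in $|\xi|\le Cb_1$ gives $z_2\circ f=z_1$. After composing with a rotation, $f$ is the stated map. It remains an isometry after $t_*$ by uniqueness \cite{CZ}. \qed

\section{Existence and derived solutions}

\begin{theorem}\label{exist}
Every admissible $\mu$ is the measure of a normalized pancake.
\end{theorem}
\begin{proof}
Let $\mu_k$ be $\mu$ plus $1/k$ times the round measure, and let $v_k=v_{\mu_k}$. Let $g_k$ be the approximating solution of Section \ref{approx} for $\mu_k$ and $T=k$.

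Let $z$ be deep at time $t_1$, and form $W$ with this base point. At time $-T$ we have $v_k=e^{2T+\eps_0-r}$ on $\{r\ge1\}$. Green's formula on $\{r>s\}$ gives $v_k(z)=e^{2T+\eps_0-s}(U+Y)$, in the notation of (\ref{ids}). That is,
$$
e^{2t_1-\eps_0}v_k(z)=(2W+W_s-Z)(s,T_1).
$$
By Proposition \ref{flux},
\begin{equation}\label{match}
|e^{2t_1-\eps_0}v_k(z)-2\Theta(\tau)|\le C\tau^{-1/30},\qquad\tau_0\le\tau\le T_1 .
\end{equation}

The flow $g_k$ becomes singular in finite time. By the proof of Lemma \ref{edge}, which works at any smaller scale, it cannot do so while some point is deep. So, given $z$, for large $k$ there is a time $t_k(z)$ at which $z$ has depth $K$. Since $|\partial_tr|\le C$ at deep points, $t_k(z)+T\to\infty$. Proposition \ref{flux} and (\ref{match}) then give
\begin{equation}\label{arrive}
|2t_k(z)+\log v_k(z)|\le C\quad\text{for large }k .
\end{equation}

So there is a time $t_0$ at which the depth of the origin is at least $2K$, and is bounded independently of $k$. At that time Lemma \ref{edge} bounds the curvature at bounded distance from the origin. Hamilton's Harnack inequality \cite{H2} says that $(t+T)R$ is nondecreasing, and so extends these bounds backward in time. Thus a subsequence converges to a complete axially symmetric solution $g$ on $(-\infty,t_0]$, with $\Rm\ge0$.

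The estimates of Section 3 pass to the limit. By (\ref{speed}) every point off the axis is deep at early times, so the charts converge to a chart onto $\R^m$. Put $V=e^{2t}v_\mu$. By (\ref{arrive}) and (\ref{two}), deep points have $V\le C$, and points with $V\le1/C$ have depth at least $2K$.

As $\mu$ is admissible, we may decrease $t_0$ so that each point of $\{V\le C\}$ is within a distance $C_\mu$ of $\{V\le1/C\}$. Let $q$ be any point, at distance $L$ from the deep set. There is a point of depth at least $2K$ within distance $L+C_\mu$ of $q$. The midpoint between the two is deep, by concavity of $\vr$. Hence $L\le C_\mu$. Lemma \ref{edge} now shows that the curvature is bounded, and Bishop--Gromov gives (\ref{vol}). By (\ref{exp}), $g$ is collapsed and $\sup\vp=1$. So $g$ is a normalized pancake. Letting $k\to\infty$ and then $\tau\to\infty$ in (\ref{match}) shows that its invariant is $v_\mu$.
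\end{proof}

\begin{lemma}\label{adm}
If $\mu$ is not supported in a closed hemisphere, or if $n=3$, then $\mu$ is admissible.
\end{lemma}
\begin{proof}
In the first case $F=\log v_\mu$ is a proper convex function, and the claim is clear.

Let $n=3$, and suppose that $F(z_k)\to\infty$ and $DF(z_k)\to0$. By convexity $F(z_k)=o(|z_k|)$. We may assume that $z_k/|z_k|\to(1,0)$, and that $z_k$ lies in the closed first quadrant. Then $\mu$ is supported in $\{\nu_1\le0\}$. The probability measures $e^{\nu\cdot z_k-F(z_k)}\mu$ have barycenters $DF(z_k)\to0$. So they converge to the measure with mass $1/2$ at each of $(0,\pm1)$. But $\nu\cdot z_k\le0$ when $\nu_1,\nu_2\le0$, so their mass near $(0,-1)$ tends to zero. This is a contradiction.
\end{proof}

\noindent{\sl Proof} (of Theorem \ref{main}). Theorem \ref{exist} defines $g_\mu$. Part (1) follows from Corollary \ref{inv}, Lemma \ref{cone} and Theorem \ref{unique}. Part (4) follows from Proposition \ref{flat} and (\ref{Vb}).

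The `if' part of (2) is Theorem \ref{unique}. For the converse, note that the axis is the set of points at which $R$ does not tend to $0$ as $t\to-\infty$. So an isometry of flows preserves it, and induces an isometry of the limit cylinders $\R^m\times\mathsf S^1$. Such a map is a Euclidean motion times an element of $\mathsf O(2)$. It preserves $\vp$, and hence the invariant (\ref{vdef}).

By (4) and Lemma \ref{cone}, $M$ is compact exactly when $v_\mu$ is proper, that is, when $\mu$ is not supported in a closed hemisphere. In that case $M$ is a compact smooth limit of spheres, so it is $\Sph^n$. A solution on $\Sph^n$ with $\Rm\ge0$ has $\Rm>0$ after its initial time, by the strong maximum principle \cite[Chapter 7]{CLN}. This proves (3). \qed

\medskip
\noindent{\sl Proof} (of Theorem \ref{three}). The curvature operator is nonnegative by \cite{Ch}, and $B$ is a noncompact simply connected surface. We verify (\ref{vol}). For $0<\sigma<\vr(q)$, the convex set $\{\vr\ge\sigma\}$ is noncompact, since $\vr$ is nondecreasing along a ray from $q$. Suppose that a component of its boundary were a closed curve. It would bound a disc containing points with $\vr<\sigma$. A minimal geodesic from such a point to $\partial B$ could not leave the disc, which is absurd.

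So every component of $\{\vr=\sigma\}$ is a properly embedded line. For $\sigma>\vr(q)/2$, one of them passes within $\vr(q)/2$ of $q$. It therefore has length at least $\vr(q)/2$ in $B(q,\vr(q))$. By the coarea formula this ball has area at least $\vr(q)^2/4$, and Bishop--Gromov gives (\ref{vol}).

If the solution is collapsed it is thus a pancake, and Theorem \ref{main} and Lemma \ref{adm} apply. Each $g_\mu$ is simply connected, because the generator of $\pi_1(\R^m\times\mathsf S^1)$ dies at the axis. If the solution is noncollapsed and not flat, it is the cylinder or the Bryant soliton, by Brendle's classification of noncompact $\kappa$-solutions \cite{Br}. \qed

\medskip
\noindent{\sl Proof} (of Corollary \ref{solitons}). We have $v_\mu(z+\sigma y)=e^{2\sigma}v_\mu(z)$, so $\mu$ is admissible. By Theorem \ref{unique}, the translations $z\mapsto z+\sigma y$ extend to diffeomorphisms $\Phi_\sigma$ of $M$ with $\Phi_\sigma^*g(t)=g(t+\sigma)$. Their generator $X$ satisfies $L_Xg=-2\Ric$ and $|X|\le|y|$. Both $X$ and $\nabla(y\cdot x)$ solve $\partial_tX=\Delta X+\Ric(X)$. So the norm of their difference is a subsolution of the heat equation, and it is $O(b)$. Since $\square b\ge2c_0b$, it vanishes. For $n\ge4$ and $|y|>2$ the measure is arbitrary on a sphere of dimension $n-3\ge1$, while the equivalence in Theorem \ref{main}(2) is by a finite dimensional group. \qed

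\medskip
{\bf Example 1.} A point mass gives the product of the cigar with $\R^{n-2}$. Two antipodal point masses give the product of the King--Rosenau sausage with $\R^{n-2}$. Any other pair of point masses gives a steady soliton shaped like a wedge, as in \cite{L1}.

{\bf Example 2.} The isometry group of the flow $g_\mu$ is $\mathsf O(2)$ times the group of Euclidean motions preserving $v_\mu$. Hence, up to scaling and time translation, there is exactly one pancake with the symmetry $\mathsf O(2)\times\mathsf O(n-1)$ considered in \cite{BBLL}. It corresponds to the round measure.

{\bf Example 3.} Take $k\ge3$ points on the circle, not all in a closed half circle. Measures with this support give solutions on $\Sph^3$ asymptotic to a fixed circumscribed $k$-gon. Modulo translations in space and time, they form a family with $k-3$ parameters.

\section{Appendix: concavity of $r$}

Put $\psi=\log\vp=\log\tanh r$. Let $k=d\psi/dr=w/\vp$ and $\gamma=2\coth2r=(1+\vp^2)/\vp$. Then $k'=-\gamma k$ and $\gamma'=-k^2$. From $\square\psi=0$ we get $\square r=-\gamma P$. Since $\Delta_g=\Delta_h+k\nabla_{\nabla r}$, this gives the first two identities in (\ref{req}). The Hessian of $r$ on $M$ has squared norm $|H|^2+k^2P^2$. Hence
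$$
\square P=-2|H|^2-2k^2P^2-2\langle\nabla r,\nabla(\gamma P)\rangle=-2|H|^2-2\gamma\langle\nabla r,\nabla P\rangle,
$$
which is the third.

We now prove Proposition \ref{concave}. For a pancake, first rescale so that $\sup\vp<1$. Then $r$ and all its derivatives are bounded. At the end we let the scale factor tend to $1$, and the bound $r\le\vr$ shows that $\vp<1$.

{\it The gradient bound.} We have $P=1$ on the axis. So the set $\{P\ge1+\eps\}$ stays a definite distance from the axis, and there the drift of $\cL$ is bounded by (\ref{conc}). Where $P\ge1$, the function $(1+r)e^{-ct}$ is a supersolution of $\cL$ for small $c>0$. As $\cL P\le0$, the maximum principle gives
$$
P-1\le(1+r)\,e^{-c(t+T)}\sup_{t=-T}(P-1)_+ .
$$
So $P\le1$ is preserved, and it holds on an ancient solution.

{\it Concavity.} Off the axis, pull back locally by the flow of $-\nabla\psi$. Then (\ref{rf}) becomes
$$
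\partial_th=-2\Ric_h+2\,d\psi\otimes d\psi,\qquad\partial_tr=\Delta_hr-\gamma P .
$$
The term $2\,d\psi\otimes d\psi$ adds $2\psi_{ij}\psi^l$ to $\partial_t\Gamma^l_{ij}$. With $\Delta_L$ the Lichnerowicz Laplacian of $h$, we find
\begin{align*}
(\partial_t-\Delta_L)H&=-\nabla^2(\gamma P)-2kP\,(kH-\gamma k\,dr\otimes dr)\\
&=-\gamma\nabla^2P+k^2(dr\otimes dP+dP\otimes dr)-k^2PH .
\end{align*}
Here $dP=2H(\nabla r,\cdot)$ and $\nabla^2P=2\nabla_{\nabla r}H+2H^2+2\Rm_h(\cdot,\nabla r,\cdot,\nabla r)$.

The concavity of $\vp$ says that $H\le2\vp\,dr\otimes dr$. So $H$ has at most one positive eigenvalue. Suppose that it has one, $\lambda$, with unit eigenvector $e$. Let $\lambda_j\le0$ be the others, and let $K_j\ge0$ be the curvatures of the planes spanned by $e$ and their eigenvectors. Taking the variation of $h$ into account,
\begin{align*}
\cL\lambda&\le-2\gamma\lambda^2+k^2\big(2\,dr(e)^2-P\big)\lambda+2\sum_jK_j\lambda_j-2\gamma\Rm_h(e,\nabla r,e,\nabla r)\\
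&\le-2\gamma\lambda^2+k^2P\lambda .
\end{align*}
On the other hand $\cL\vp=(\gamma+2\vp)wP\ge k^2P\vp$, and $\gamma\vp\ge1$. Hence $\hat\lambda=\lambda/\vp$ satisfies
$$
\cL\hat\lambda\le2\langle\nabla\psi,\nabla\hat\lambda\rangle-2\hat\lambda^2\quad\text{where }\hat\lambda>0 .
$$

The tensor $H/\vp=(w\vp)^{-1}\nabla_h^2\vp+2\,dr\otimes dr$ is smooth on the double of $B$, and it is bounded together with its derivative. It is nonpositive on the axis. Indeed, its tangential part is nonpositive because $\vp$ is concave, and its mixed part vanishes by reflection symmetry. Its normal part is nonpositive because $P\le1$, with equality on the axis. So $\{\hat\lambda\ge\eps\}$ stays a definite distance from the axis, and the maximum principle applies. It shows that $H\le0$ is preserved, and that $\hat\lambda\le1/(2(t+T))$ on any solution defined from time $-T$. Letting $T\to\infty$ completes the proof. \qed

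\end{document}
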